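\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\R{{\mathcal R}}
\def\a{\alpha}
\def\f{\varphi}
\def\k{\kappa}
\def\q{{\mathbf q}}
\def\1{{\mathbf 1}}
\def\<{\langle}
\def\>{\rangle}
\def\ev{{\rm ev}}
\def\Fer{{\rm Fer}}
\def\vir{{\rm Vir}}
\def\dG{{\rm d}\Gamma}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Strict locality and minimal length\\ in massless wedge-local nets}
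\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide strict locality for two families of massless wedge-local nets
constructed from Longo-Witten endomorphisms.
For the Virasoro net with $c=\frac12$ and an inner function with a single zero,
the vacuum is cyclic for the algebra of every double cone.
The same holds for free fermions coupled along any Dynkin diagram of type ADE.
This gives Haag-Kastler nets which are asymptotically complete with respect to
waves and have a nontrivial S-matrix.

In contrast, the Buchholz-Lechner-Summers deformation of a nontrivial chiral net
is never strictly local: double cones whose area is small compared with the
deformation parameter contain no observables other than scalars.
\end{abstract}

\section{Introduction}\label{introduction}
A quantum field theory in two dimensions can be constructed in two steps. One
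first defines a von Neumann algebra for a wedge, and then shows that the
intersections of opposite wedge algebras are large \cite{Borchers92}.
For massive models the second step has been carried out by modular nuclearity, in
part only for double cones above a minimal size \cite{Lechner08,AL17}, and by a
twisting procedure \cite{Tanimoto14}. Both methods rest on the split property for
wedges, which fails already for a chiral conformal theory.

For massless theories the first step is well understood.
Dybalski and Tanimoto \cite{DT11} showed that the Buchholz-Lechner-Summers (BLS)
deformation \cite{BLS} of a chiral net is interacting and asymptotically complete
in the sense of Buchholz' theory of waves \cite{Buchholz75}.
Tanimoto \cite{Tanimoto12} recovered this model from its S-matrix
$e^{i\k P\otimes P}$, and used the endomorphisms of Longo and Witten \cite{LW11} to
obtain further wedge-local nets from inner symmetries and from inner functions
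$\f$. Bischoff and Tanimoto enlarged these families \cite{BT13,BT15}.
The strictly local observables were computed in \cite{Tanimoto12} for inner
symmetries, and there they do not interact. For the BLS deformation and for
nonconstant $\f$ the question was left open. The closest later result that we know
is due to Lechner and Scotford \cite{LS22}, who proved that the lightray restriction
of a BLS-deformed massive free field has no local observables.

In this paper we prove that the model of \cite[Section 5.3]{Tanimoto12} with
asymptotic algebra $\vir_{1/2}\otimes\vir_{1/2}$ and
\begin{equation}\label{eq:phi}
\f(s)=\frac{1+i\k s}{1-i\k s},\qquad \k>0,
\end{equation}
is strictly local, with no restriction on the size of the double cones. More
generally, we place a Majorana fermion on each vertex of a bipartite graph and
let neighbours scatter with $\f$. The model is strictly local whenever the
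adjacency matrix has norm less than $2$ (Theorem \ref{th:local}). To our knowledge
these are the first local nets which are asymptotically complete with respect to
waves and have a nontrivial S-matrix. Up to sign, \eqref{eq:phi} is the scattering
function proposed by Al.~Zamolodchikov for the flow from the tricritical to the
critical Ising model \cite{Zamolodchikov91}; see \cite{DMS95} for its form factors.

We also settle the question for the BLS deformation, in the opposite direction.
For every nontrivial chiral net, the algebra of a double cone is trivial if its
area is below a constant times $\k$ (Theorem \ref{th:minimal}). Absence of local
observables for this S-matrix has been suggested on physical grounds by
Dubovsky, Flauger and Gorbenko \cite{DFG12}.

Our existence proof produces local observables by a conditional expectation onto
the wedge algebra. The main estimate bounds the number of particles per unit
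rapidity in any state of finite mean particle number which looks like the vacuum
on both sides of the edge of the wedge. It comes from the Pauli principle, and it
involves the kernel of the thermodynamic Bethe ansatz
(cf.\ \cite{Zamolodchikov91,AhnLeClair}). It implies that a certain Markov chain has
sublinear entropy. That sublinear entropy leads to amenability is an idea of Avez
and of Kaimanovich and Vershik \cite{Avez74,KV83}, transferred to tracial von Neumann
algebras by Das and Peterson \cite{DP22}; see \cite{Zhou26} for Poisson boundaries of
general algebras. We prove the type III statement that we need, using the Markov
generator of Chen, Kastoryano and Gily\'en \cite{CKG23}, the resolvent method of
Petz \cite{Petz86} and the maps of Accardi and Cecchini \cite{AC82}.

Section \ref{preliminaries} defines the models. In Section \ref{expectation} we
construct the conditional expectation, and in Section \ref{locality} we prove strict
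locality. Section \ref{bls}, which is independent of these two, treats the BLS
deformation. The cases that remain open are listed in Section \ref{conclusion}.

\section{Preliminaries}\label{preliminaries}
\subsection{Borchers triples and strict locality}
We use lightray coordinates $t=(t_+,t_-)$, in which the right wedge is
$W_{\rm R}=\{t_+<0<t_-\}$. A {\bf Borchers triple} $(\M,T,\Omega)$ consists of a von
Neumann algebra $\M$, a positive energy representation $T$ of $\RR^2$ with
$\M(t):=\Ad T(t)(\M)\subset\M$ for $t\in W_{\rm R}$, and an invariant unit vector
$\Omega$, unique up to a phase, which is cyclic and separating for $\M$. The algebras
of double cones are $\M(s)\cap\M(t)'$, $t-s\in W_{\rm R}$. The triple is
{\bf strictly local} if $\Omega$ is cyclic for all of them.

We write $\omega=\<\Omega,\cdot\,\Omega\>$, and $\Delta$, $J$ and
$\sigma_z=\Ad\Delta^{iz}$ for modular objects. By Takesaki's theorem
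\cite[Theorem IX.4.2]{Takesaki}, a von Neumann subalgebra $\D\subset\M$ invariant
under $\sigma$ is the range of an $\omega$-preserving conditional expectation,
implemented by the projection onto $\overline{\D\Omega}$. In particular,
\begin{equation}\label{eq:takesaki}
z\in\M \mbox{ and } z\Omega\in\overline{\D\Omega}\quad\Longrightarrow\quad z\in\D.
\end{equation}

Given two chiral nets $\A_\pm$ and a suitable unitary $S$, the wedge algebra of
\cite{Tanimoto12} is
\begin{equation}\label{eq:MS}
\M_S=\{x\otimes\1,\ \Ad S(\1\otimes y): x\in\A_+(\RR_-),\ y\in\A_-(\RR_+)\}''.
\end{equation}
Suppose that $S$ commutes with the translations and fixes the vectors with one
factor equal to the vacuum. Suppose also that $\M_S$ commutes with
$\Ad S(\A_+(\RR_+)\otimes\1)$ and with $\1\otimes\A_-(\RR_-)$. Then $\M_S$ defines an
asymptotically complete Borchers triple with S-matrix $S$
\cite[Proposition 2.2]{BT13}.

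\subsection{The free Majorana fermion}
Let $\F=\bigoplus_n\F^n$ be the antisymmetric Fock space over $L^2(\RR_+,dp)$. For
$f\in L^2(\RR)$ put $\hat f(p)=(2\pi)^{-1/2}\int e^{ipu}f(u)\,du$,
$f^+=\hat f|_{\RR_+}$ and
\[
\psi(f)=a^*(f^+)+a((\bar f)^+).
\]
Then $\psi(f)^*=\psi(\bar f)$, $\{\psi(f)^*,\psi(g)\}=\<f,g\>$ and
$\|\psi(f)\|\le\|f\|$. Let $\Fer(I)=\{\psi(f):f\in L^2(I)\}''$, and let $Z$ be the
parity operator. We use the following standard facts (see \cite{LW11,BT13}).

The vacuum is cyclic for $\Fer(I)$ for every interval $I$. The algebra
$\Fer(\RR_\pm)$ is a factor, and its commutant is generated by $\psi(f)Z$,
$f\in L^2(\RR_\mp)$. Its modular group consists of dilations, which translate the
{\bf rapidity} $\theta=\log p$. Its modular conjugation is complex conjugation of wave
functions, up to a phase depending on the particle number. The even part of $\Fer$,
acting on $\F^\ev=\bigoplus_n\F^{2n}$, is the Virasoro net $\vir_{1/2}$.

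Functions of $p$ act on $L^2(\RR)$ as multipliers of $\hat f$. If $\eta$ is an inner
function on the upper half-plane with $\eta(-p)=\overline{\eta(p)}$, then
$\Ad\Gamma(\eta)(\psi(f))=\psi(\eta f)$ and $\eta L^2(\RR_+)\subset L^2(\RR_+)$.

\subsection{Borchers triples associated with bipartite graphs}
Let $\G$ be a finite simple bipartite graph with vertex set $V=V_+\sqcup V_-$ and
adjacency matrix $D$. We take a copy $\F_\a$ of $\F$ for each $\a\in V$ and put
$\H=\bigotimes_\a\F_\a$. This is the ordinary tensor product, so fields of different
species commute. We also regard $\F_\a$ as the subspace of $\H$ where the other
species are in the vacuum. With $T_\a$ the translations of species $\a$, let
\[
T(t)=\prod_{\a\in V_+}T_\a(t_+)\prod_{\a\in V_-}T_\a(t_-).
\]
Let $\f$ be the function \eqref{eq:phi}. A change of scale allows us to take $\k=1$,
which we do until the end of Section \ref{locality}. Let $S$ be the multiplication
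of wave functions by $\prod\f(pq)$, the product running over all unordered pairs of
particles of adjacent species, with momenta $p$ and $q$.

Fix $\a$, and let $\q=(q_1,\dots,q_n)$ denote the momenta of all particles of species
adjacent to $\a$. In the spectral decomposition with respect to $\q$,
\begin{equation}\label{eq:fibre}
\Ad S(\psi_\a(f))=\int^\oplus\psi_\a(\eta_\q f),\qquad
\eta_\q(p)=\prod_j\f(pq_j).
\end{equation}
Put $\RR_\a=\RR_\mp$ for $\a\in V_\pm$, and
\[
\N_\a=\begin{cases}\Fer_\a(\RR_-)&(\a\in V_+),\\
\Ad S(\Fer_\a(\RR_+))&(\a\in V_-),\end{cases}
\qquad \N=\bigvee_\a\N_\a.
\]
Restriction to $\F_\a$ identifies $\N_\a$ with $\Fer(\RR_\a)$. Let $\N^\ev$ be the
subalgebra of $\N$ commuting with all $Z_\a$, and let $\M_\G$ be its restriction to
$\H^\ev=\bigotimes_\a\F_\a^\ev$. The following is essentially contained in
\cite{Tanimoto12,BT13,BT15}.

\begin{proposition}\label{pr:triple}
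$(\N,T,\Omega)$ is a Borchers triple. Let $\Delta_0,J_0$ be the modular objects of
$\N_0=\bigotimes_\a\Fer(\RR_\a)$. Then $\Delta=\Delta_0$ and $J=SJ_0$, and $\N'$ is
generated by
\[
\Ad S(\psi_\a(f)Z_\a)\ \ (\a\in V_+,\ f\in L^2(\RR_+)),\qquad
\psi_\a(f)Z_\a\ \ (\a\in V_-,\ f\in L^2(\RR_-)).
\]
Moreover, $\M_\G$ is the algebra \eqref{eq:MS} for the chiral nets
$\A_\pm=\vir_{1/2}^{\otimes V_\pm}$.
\end{proposition}
\begin{proof}
Let $\N^1$ be generated by the displayed operators. It commutes with $\N$ by
\eqref{eq:fibre}. Let $x$ and $y$ belong to the tensor factors of $\N_0$ labelled by
$V_+$ and $V_-$. Then $x\Ad S(y)\Omega=xy\Omega$ and
$(x\Ad S(y))^*\Omega=Sx^*y^*\Omega$, and similar formulas hold for $\N^1$. So $\Omega$
is cyclic for both algebras, and the Tomita operators satisfy
$\Sigma\supset S\Sigma_0$ and $\Sigma^*\supset S\Sigma_0^*$.

Since $S$ commutes with $\Delta_0$ and $J_0SJ_0=S^*$, the second inclusion gives
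$\Sigma\subset\Sigma_0S^*=S\Sigma_0$. This determines $\Delta$ and $J$. Now $\N^1$ and
the algebra generated by the even parts of the $\N_\a$ are modular invariant, with
cyclic subspaces $\H$ and $\H^\ev$. The remaining claims follow from
\eqref{eq:takesaki}.
\end{proof}

When $\G$ is a single edge, $\M_\G$ is the model of \cite[Section 5.3]{Tanimoto12}.
In Sections \ref{expectation} and \ref{locality} we assume that $\|D\|<2$.
Equivalently, the components of $\G$ are Dynkin diagrams of type ADE.

\section{A conditional expectation onto the wedge algebra}\label{expectation}
\subsection{The density estimate}
We realize each one-particle space as $L^2(\RR,d\theta)$. For a one-particle operator
$h$ we write $\dG_\a(h)$ for its second quantization on $\F_\a$, and we put
$\dG(h)=\sum_\a\dG_\a(h)$ and $N=\dG(\1)$. A density matrix $\rho$ on $\H$ is called a
{\bf two-sided vacuum} if it coincides with $\omega$ on $\N$ and on $\N'$.

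\begin{lemma}\label{lm:density}
There is a constant $c_0$ such that
$\Tr\rho\,\dG_\a(1_{[s,s+1]}(\theta))\le c_0$ for all $\a\in V$, all $s\in\RR$ and all
two-sided vacua $\rho$ with $\Tr\rho N<\infty$.
\end{lemma}
\begin{proof}
Fix an even $g\in C_c^\infty(\RR)$ with $g\ge1_{[-1,1]}$, and put
\[
\nu_\a(s)=\Tr\rho\,\dG_\a(g(\theta-s)^2),\qquad
\bar\nu_\a=\sup_s\nu_\a(s)<\infty.
\]
On $L^2(\RR)$, let $\Pi_\pm$ be the projection onto $L^2(\RR_\pm)$ and $C_0$ the
projection onto positive momenta. Let $m$ be the multiplier
$1_{p<0}\,g(\log|p|-s)$. The Hilbert-Schmidt norm
$c=\|\Pi_+m\Pi_-\|_2=\|\Pi_-m\Pi_+\|_2$ is finite, and it is independent of $s$ by
dilation invariance.

Fix $\a$. Disintegrating $\rho$ with respect to $\q$, we obtain a probability measure
for $\q$, with expectation $\mathbb E$, and states $\rho_\q$ on $B(\F_\a)$. Define
$0\le C_\q\le\1$ by $\<f,C_\q f'\>=\rho_\q(\psi(f)^*\psi(f'))$, and put
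\[
C=\mathbb E\,C_\q,\qquad \tilde C=\mathbb E\,\eta_\q^*C_\q\eta_\q.
\]
Since $\rho$ is a two-sided vacuum, Proposition \ref{pr:triple} and \eqref{eq:fibre}
give
\begin{equation}\label{eq:vac}
\Pi_-C\Pi_-=\Pi_-C_0\Pi_-,\qquad \Pi_+\tilde C\Pi_+=\Pi_+C_0\Pi_+.
\end{equation}
The function $\eta_\q$ is a finite Blaschke product, so
\[
\1=\Pi_-+\eta_\q\Pi_+\eta_\q^*+\sum_j|e_j\>\<e_j|,\qquad
\hat e_j(p)=\sqrt{\frac{q_j}{\pi}}\,\frac{1}{1-ipq_j}\prod_{l<j}\f(pq_l).
\]
We insert this in $\nu_\a(s)=\mathbb E\Tr(mC_\q m)$. As $m$ commutes with $\eta_\q$ and
$C_\q\le\1$,
\begin{equation}\label{eq:three}
\nu_\a(s)\le\|C^{1/2}m\Pi_-\|_2^2+\|\tilde C^{1/2}m\Pi_+\|_2^2
+\mathbb E\sum_j\|me_j\|^2.
\end{equation}
By \eqref{eq:vac} and $C_0m=0$,
\[
\|C^{1/2}m\Pi_-\|_2\le\|C^{1/2}\Pi_-m\Pi_-\|_2+c
=\|C_0\Pi_-m\Pi_-\|_2+c=\|C_0\Pi_+m\Pi_-\|_2+c\le2c.
\]
The second term of \eqref{eq:three} is treated in the same way. For the third,
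\[
\|me_j\|^2=\int\frac{g(\log q_j-(r-s))^2}{2\pi\cosh r}\,dr,\qquad
\int\frac{dr}{2\pi\cosh r}=\frac12.
\]
Hence $\bar\nu_\a\le8c^2+\frac12\sum_\gamma D_{\a\gamma}\bar\nu_\gamma$. Taking Euclidean
norms and using $\|D\|<2$, we obtain a bound on $\bar\nu$ independent of $\rho$.
\end{proof}

\subsection{A Markov chain with sublinear entropy}
For a normal map $\Phi$ on $B(\H)$ we denote by $\Phi_*$ its action on density
matrices. Let $\rho_0=|\Omega\>\<\Omega|$. Below, $C$ denotes constants independent
of $k$.

\begin{lemma}\label{lm:chain}
There is a normal unital map $\Phi(z)=\int w^*zw\,d\mathsf m(w)$, where $\mathsf m$ is
a measure on a norm separable subset of $\N$ with $\int\|w\|^2d\mathsf m<\infty$, with
the following properties.
\begin{enumerate}
\item[(a)] The norm support of $\mathsf m$ contains $\1$ and a set generating $\N$.
\item[(b)] $\Phi_*\rho_0$ commutes with $J$.
\item[(c)] The states $\rho_k=\Phi_*^k\rho_0$, $k\ge1$, are two-sided vacua, and
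\[
\Tr\rho_k\,\dG(1+\theta^2)\le k,\qquad \Tr\rho_k\,\dG(-\partial_\theta^2)\le Ck^5.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ be a one-particle vector of species $\a$ with $J\xi=\xi$, whose Fourier
transform in $\theta$ is in $C_c^\infty$. The element of $\N_\a$ with $L\Omega=\xi$ is
$L=a^*(\xi)+a(J\Delta^{1/2}\xi)$, conjugated by $S$ if $\a\in V_-$. It is entire for
$\sigma$. Such vectors span a core for $\Delta^{1/2}$ on the one-particle space, so we
can choose a sequence $L_1,L_2,\dots$ of such elements which generates $\N$. For
each of them we define, following \cite{CKG23},
\[
K=\int\frac{\sigma_{s-i/4}(L^*L)}{\cosh2\pi s}\,ds\in\N_\a,\qquad
\L(z)=L^*zL-K^*z-zK.
\]
We have $\int\Delta^{is}(\cosh2\pi s)^{-1}ds=(\Delta^{1/4}+\Delta^{-1/4})^{-1}$. It
follows that $K+K^*=L^*L$ and $JK\Omega=K\Omega$. Put
\[
\Phi=\sum_{n\ge1}2^{-n}\int_0^1e^{t\L_n}\,dt.
\]
We are free to multiply each $L_n$ by a small positive number, and we first arrange
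that $\|L_n\|,\|K_n\|\le1$. The Dyson expansion represents $\Phi$ in the required
form, with $w=e^{-t_lK_n}L_n\cdots L_ne^{-t_0K_n}$ and Lebesgue measure on
$t_0+\dots+t_l\le1$, weighted by $2^{-n}$. The terms $l=0,1$ give (a).

Let $\L'$ be defined as $\L$, with $JLJ$ and $JKJ$ in place of $L$ and $K$. Then
$\L'_*$ commutes with $\L_*$, and $\L'_*\rho_0=\L_*\rho_0$ because $L\Omega$ and
$K\Omega$ are $J$-invariant. Hence
$e^{t\L_*}\rho_0=e^{t\L'_*}\rho_0=J(e^{t\L_*}\rho_0)J$, which proves (b).

The map $\Phi$ fixes $\N'$ pointwise and preserves $\N$. So $\Phi_*\rho_0$ equals
$\omega$ on $\N'$, and by (b) also on $\N$. Therefore $\Phi_*$ preserves the set of
two-sided vacua.

For the estimates, let first $\a\in V_+$, and let $X$ be $\dG(1+\theta^2)$ or
$Y:=\dG(-\partial_\theta^2)$. The commutators $[X,L]$ and $[X,K]$ are bounded: the
one-particle vectors occurring in $\sigma_{s\pm i/4}(L)$ are Schwartz functions, with
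seminorms growing polynomially in $s$. For $X_\epsilon=X(1+\epsilon X)^{-1}$ we have
\[
\L(X_\epsilon)=L^*[X_\epsilon,L]+[K,X_\epsilon],\qquad
\|\L(X_\epsilon)\|\le\|L\|\,\|[X,L]\|+\|[X,K]\|.
\]
Also, $L$ and $K$ change $N$ by at most $2$, so $\L(W)\le c_LW$ for
$W=2^{\min(N,M)}$, uniformly in $M$. After rescaling $L$, these constants are at most
$1$. Letting $\epsilon\to0$ and $M\to\infty$, we find for $0\le t\le1$ that
$e^{t\L_*}$ increases $\Tr\rho X$ by at most $1$, and multiplies $\Tr\rho\,2^N$ by at
most $e$.

For $\a\in V_-$ the same holds after conjugation by $S$, which commutes with $N$ and
$\dG(1+\theta^2)$. This proves the first estimate in (c). It also gives
$\Tr\rho_k2^N\le e^k$, hence $\Tr\rho_kN^3\le Ck^3$.

Finally, $\|Y^{1/2}\Psi\|$ is the norm of the gradient of the wave function $\Psi$.
Since $|\partial_\theta\arg\f(e^\theta)|\le1$, we have
\[
\|Y^{1/2}S^{\pm1}\Psi\|\le\|Y^{1/2}\Psi\|+\|N^{3/2}\Psi\|.
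\]
Thus $(\Tr\rho_kY)^{1/2}$ increases by at most $C(k+1)^{3/2}$ in one step. This gives
the second estimate.
\end{proof}

\begin{lemma}\label{lm:entropy}
The entropy $\Ent(\rho_k)=-\Tr\rho_k\log\rho_k$ is finite, and it is
$O(k^{1/3}\log k)$.
\end{lemma}
\begin{proof}
We count separately the particles with $|\theta|\le k^{1/3}$ and with
$|\theta|>k^{1/3}$. Lemmas \ref{lm:density} and \ref{lm:chain} give
$\Tr\rho_kN\le Ck^{1/3}$.

The operator $h=1+\theta^2-\partial_\theta^2$ has the simple eigenvalues
$2,4,6,\dots$, and $\Tr\rho_k\dG(h)\le M:=Ck^5$, where we may assume $M\ge1$. Put
$X=(2\log M)N+M^{-1}\dG(h)$. Then
\[
\log\Tr e^{-X}\le|V|M^{-2}\sum_{j\ge1}e^{-2j/M}\le|V|.
\]
The claim follows from the Gibbs inequality
$\Ent(\rho)\le\Tr\rho X+\log\Tr e^{-X}$.
\end{proof}

\subsection{The limit of the chain}
\begin{proposition}\label{pr:expectation}
There is a conditional expectation $E:B(\H)\to\N$, not necessarily normal, such that
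$\omega\circ E$ is a weak$^*$ limit point of the states $\rho_k$. In particular, $\N$
is injective.
\end{proposition}
\begin{proof}
Fix $k$ and write $\rho=\rho_k$, $\rho'=\rho_{k+1}$. Let $\mathbf D$ be the relative
modular operator $X\mapsto\rho'X\rho^{-1}$, acting on Hilbert-Schmidt operators $X$
which vanish on $\ker\rho$. For $y\in\N$ we have
\[
\|y\rho^{1/2}\|_2=\|y\Omega\|,\qquad
\|\mathbf D^{1/2}y\rho^{1/2}\|_2^2\le\Tr\rho'yy^*=\|\Delta^{1/2}y\Omega\|^2.
\]
For a positive operator $A$ and $\lambda>0$,
\[
\<\xi,(\lambda+A)^{-1}\xi\>=\sup_\zeta\left(2\,{\rm Re}\<\xi,\zeta\>
-\lambda\|\zeta\|^2-\|A^{1/2}\zeta\|^2\right).
\]
Testing with $\zeta=y\rho^{1/2}$ and $\zeta=y\Omega$, we obtain for $x\in\N$
\[
g_x(\lambda):=\<x\rho^{1/2},(\lambda+\mathbf D)^{-1}x\rho^{1/2}\>
-\<x\Omega,(\lambda+\Delta)^{-1}x\Omega\>\ge0.
\]
Define a sesquilinear form on $\N$ by
\[
\beta_k(x,y)=\<x\Omega,\Delta^{1/2}y\Omega\>
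-\Tr(x^*\rho_{k+1}^{1/2}y\rho_k^{1/2}).
\]
The formula
$\sqrt r=\frac1\pi\int_0^\infty(\frac1\lambda-\frac1{\lambda+r})\lambda^{1/2}d\lambda$
shows that
\begin{equation}\label{eq:beta}
0\le\beta_k(x,x)=\frac1\pi\int_0^\infty\lambda^{1/2}g_x(\lambda)\,d\lambda\le\|x\|^2.
\end{equation}

Let $\mu$ be the spectral measure of $\Delta$ in $w\Omega$, and $\nu$ that of
$\mathbf D$ in $w\rho^{1/2}$, both integrated against $d\mathsf m(w)$. They are
probability measures. By Lemma \ref{lm:chain}(b), $\mu$ is invariant under
$r\mapsto1/r$. Moreover $c_1:=\int r\,d\mu=\int\omega(ww^*)\,d\mathsf m$ is finite.
Hence $\int\log r\,d\mu=0$.

Let $(u_l)$ and $(u'_j)$ be eigenvectors of $\rho$ and $\rho'$, with eigenvalues $r_l$
and $r'_j$. The measure $\nu$ puts the weight
$r_l\int|\<u'_j,wu_l\>|^2d\mathsf m$ at $r'_j/r_l$. These weights sum over $j$ to $r_l$
and over $l$ to $r'_j$. Hence $-\int\log r\,d\nu=\Ent(\rho')-\Ent(\rho)$.

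The function $g(\lambda)=\int g_w(\lambda)\,d\mathsf m=\int(\lambda+r)^{-1}d(\nu-\mu)$
therefore satisfies
\[
\int_0^\infty g(\lambda)\,d\lambda=\Ent(\rho_{k+1})-\Ent(\rho_k)=:\epsilon_k,
\qquad 0\le g(\lambda)\le\frac1\lambda-\int\frac{d\mu}{\lambda+r}\le\frac{c_1}{\lambda^2}.
\]
By Lemma \ref{lm:entropy}, $\epsilon_k\to0$ along a subsequence, to which we now
restrict. By \eqref{eq:beta}, for every $R>0$,
\[
\pi\int\beta_k(w,w)\,d\mathsf m\le R^{1/2}\epsilon_k+2c_1R^{-1/2},
\]
so the left-hand side tends to $0$. The seminorms $\beta_k(x,x)^{1/2}$ are dominated
by $\|x\|$. It follows that $\beta_k(w,w)\to0$ for each $w\in\supp\mathsf m$, and then
$\beta_k(w,y)\to0$ for all $y\in\N$ by the Cauchy-Schwarz inequality. The case $w=\1$
says that $\|\rho_{k+1}^{1/2}-\rho_k^{1/2}\|_2\to0$.

The map $U_k:Jy\Omega\mapsto\rho_k^{1/2}y^*$, $y\in\N$, extends to an isometry from
$\H$ into the Hilbert-Schmidt operators. It intertwines $JyJ$ with right
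multiplication by $y^*$. Letting $z\in B(\H)$ act by left multiplication, we obtain
unital completely positive maps $E_k(z)=U_k^*zU_k\in\N$ with
$\omega(E_k(z))=\Tr\rho_kz$ (cf.\ \cite{AC82}). For $x,y\in\N$,
\[
\<E_k(x)\Omega,\Delta^{1/2}y\Omega\>=\Tr(x^*\rho_k^{1/2}y\rho_k^{1/2}).
\]
Let $E$ be a pointwise weak$^*$ limit point of $(E_k)$. For $w\in\supp\mathsf m$ we get
\[
\<(w-E(w))\Omega,\Delta^{1/2}y\Omega\>=\lim_k\beta_k(w,y)=0\qquad(y\in\N),
\]
so $E(w)=w$. The restriction $E|_\N$ preserves the faithful normal state $\omega$, hence
it is normal and its fixed points form a von Neumann algebra. By Lemma
\ref{lm:chain}(a), this algebra is $\N$. Thus $E$ is a projection of norm one onto
$\N$, that is, a conditional expectation.
\end{proof}

\section{Strict locality of the ADE models}\label{locality}
\subsection{Construction of local observables}
For the double cone $O$ determined by $s,t$ with $t-s\in W_{\rm R}$, put
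$\A(O)=\N^\ev(s)\cap\N(t)'$. Its restriction to $\H^\ev$ is contained in
$\M_\G(s)\cap\M_\G(t)'$. Let $E_\a:\N\to\N_\a\cong\Fer(\RR_\a)$ be the
$\omega$-preserving conditional expectation.

\begin{lemma}\label{lm:observables}
Let $t\in W_{\rm R}$ and $\a\in V$. Put $I=(t_+,0)$ if $\a\in V_+$, and $I=(0,t_-)$ if
$\a\in V_-$. Let $f\in C_c^\infty(I)$ with $\|f\|=1$, and
$f_\lambda(u)=e^{-i\lambda u}f(u)$. There are a constant $C$ and elements
$z_\lambda\in\N^\ev\cap\N(t)'$ such that
\[
\|E_\a(z_\lambda)-\psi(f_\lambda)\psi(f_\lambda)^*\|\le C/\lambda\qquad(\lambda\ge1).
\]
\end{lemma}
\begin{proof}
Let $x=\psi_\a(f_\lambda)\psi_\a(f_\lambda)^*$. By Proposition \ref{pr:triple}, one of
$x$ and $\Ad S(x)$ belongs to $\N_\a$ and the other to $\N(t)'$. Call them $x^\circ$ and
$x^\bullet$, respectively. Since $\N(t)\subset\N$ and $E$ is $\N$-bimodular,
$E(x^\bullet)\in\N\cap\N(t)'$. Let $z_\lambda$ be the average of $E(x^\bullet)$ over the
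finite group generated by the $\Ad Z_\gamma$.

For $p\ge\lambda/2$ and $q>0$,
\[
|\f(pq)-\f(\lambda q)|=\frac{2q|p-\lambda|}{|1-ipq|\,|1-i\lambda q|}
\le\frac{2|p-\lambda|}{\lambda\cosh\log(\lambda q)}.
\]
For $p<\lambda/2$ we use $|\eta_\q(p)-\eta_\q(\lambda)|\le2$. Together, for all real $p$,
\[
|\eta_\q(p)-\eta_\q(\lambda)|\le\frac{|p-\lambda|}{\lambda}\,Q_\lambda(\q),\qquad
Q_\lambda(\q)=4+\sum_j\frac{2}{\cosh\log(\lambda q_j)}.
\]
Hence $\|(\eta_\q-\eta_\q(\lambda))f_\lambda\|\le\|f'\|Q_\lambda(\q)/\lambda$.
Multiplying $f_\lambda$ by the phase $\eta_\q(\lambda)$ does not change $x$. So
\eqref{eq:fibre} yields
\[
\pm(x^\bullet-x^\circ)\le\delta_\lambda:=\min\{1,\,2\|f'\|Q_\lambda(\q)/\lambda\}.
\]
By Lemma \ref{lm:density}, $\Tr\rho_kQ_\lambda$ is bounded uniformly in $k$ and
$\lambda$. Therefore $\omega(E(\delta_\lambda))\le C/\lambda$.

The operator $\delta_\lambda$ commutes with the factor $\N_\a$. Thus
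$E_\a E(\delta_\lambda)$ is central in $\N_\a$, and equals the scalar
$\omega(E(\delta_\lambda))$. It follows that
$\|E_\a E(x^\bullet)-x^\circ\|\le C/\lambda$. Averaging over the parities preserves this
bound.
\end{proof}

\subsection{Cyclicity of the vacuum}
\begin{theorem}\label{th:local}
Let $\G$ be a finite simple bipartite graph whose adjacency matrix has norm less than
$2$. Then the Borchers triple $(\M_\G,T,\Omega)$ on $\H^\ev$ is strictly local.
\end{theorem}
\begin{proof}
Let $O$ be a double cone. After a translation, it contains the closure of the double
cone with algebra $\N^\ev\cap\N(t)'$, for some $t\in W_{\rm R}$. Let $\C$ be the union
of the algebras $\A(O_1)$ with $\overline{O_1}\subset O$. Let $e$ be the projection onto
$\K=\overline{\C\Omega}$. We must show that $\K=\H^\ev$.

\smallskip\noindent{\it Step 1: reduction to one species.}
Let $z\in\C$ and $\zeta\perp\K$. Each $T_\a$ commutes with $S$, so
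$\Ad T_\a(r)(z)\in\C$ for small $r$. Thus $\<\zeta,T_\a(r)z\Omega\>$ vanishes for small
$r$, and then for all $r$ by positivity of the generator. The same argument applies to
the modular group of a wedge containing $O$, using analyticity in a strip. Hence $e$
commutes with all $T_\a(r)$ and with $\Delta^{is}$.

The algebra $\D=\N^\ev\cap\{e\}'$ is therefore modular invariant. It contains a
translate of $\C$, so $\overline{\D\Omega}=\K$. By \eqref{eq:takesaki},
\begin{equation}\label{eq:D}
\D=\{z\in\N:z\Omega\in\K\}.
\end{equation}
It suffices to prove $\F_\a^\ev\subset\K$ for each $\a$. Indeed, $\D$ then contains the
even part of each $\N_\a$, and these generate $\N^\ev$.

Fix $\a$. The subspace $\F_\a$ consists of the vectors invariant under all $T_\gamma$,
$\gamma\ne\a$. So $e$ restricts to a projection $e_\a$ on $\F_\a$, which commutes with
translations and dilations. With $z_\lambda$ as in Lemma \ref{lm:observables},
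$y_\lambda=E_\a(z_\lambda)$ belongs to $\D$ by \eqref{eq:D}. From now on we work on
$\F_\a=\F$, and write $n(g)=a^*(g^+)a(g^+)$. Since
$\|\psi(f_\lambda)-a^*(f_\lambda^+)\|\le\|f'\|/\lambda$, the lemma gives
\begin{equation}\label{eq:comm}
\|[e_\a,n(f_\lambda)]\|\le C/\lambda.
\end{equation}

\smallskip\noindent{\it Step 2: $e_\a$ is a multiplication operator.}
Let $g$ be a translate of $f$ with $g(0)\ne0$. Put
\[
g_{p,\ell}(u)=\ell^{-1/2}g(u/\ell)e^{-ipu},\qquad n_{p,\ell}=n(g_{p,\ell}).
\]
Translating and dilating \eqref{eq:comm}, we get
$\|[e_\a,n_{p,\ell}]\|\le C/(p\ell)$ for $p\ell\ge1$. For fixed $p>0$ and
$\ell\to\infty$, we have $n_{p,\ell}\to0$ strongly and $\|g_{p,\ell}^+\|\to1$. The
relation $n_{p,\ell}^2=\|g_{p,\ell}^+\|^2n_{p,\ell}$ gives
\[
\|g_{p,\ell}^+\|^2\,[e_\a,n_{p,\ell}]
=n_{p,\ell}[e_\a,n_{p,\ell}]+[e_\a,n_{p,\ell}]n_{p,\ell}.
\]
Hence $\ell\,[e_\a,n_{p,\ell}]\to0$ weakly.

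Let $h\in C_c((0,\infty))$ be real, and put
$X_\ell=\int h(p)\,\ell\,n_{p,\ell}\,dp$. The commutators $[e_\a,X_\ell]$ are uniformly
bounded for large $\ell$, and tend weakly to $0$. We have $X_\ell=\dG(B_\ell)$, where
$B_\ell$ is the compression to positive momenta of
$2\pi\,g(u/\ell)\,h(p)\,\bar g(u/\ell)$. So $B_\ell\to\tilde h:=2\pi|g(0)|^2h$ strongly,
and $e^{isX_\ell}\to\Gamma(e^{is\tilde h})$ strongly. Passing to the weak limit in
\[
[e_\a,e^{iX_\ell}]=i\int_0^1e^{isX_\ell}[e_\a,X_\ell]e^{i(1-s)X_\ell}\,ds,
\]
we see that $e_\a$ commutes with $\Gamma(e^{i\tilde h})$.

These operators separate finite configurations of momenta. They therefore generate
the maximal abelian algebra of multiplications by symmetric functions on $\F$. So on
each $\F^n$, $e_\a$ is the multiplication by the indicator function of a set.

\smallskip\noindent{\it Step 3: the sets are null or full.}
Call an even element $y\in\D\cap\N_\a$ {\it localized} if it commutes with $\psi(g)$ for
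all $g\perp L^2(I)$. The elements $y_\lambda$ are localized, because $z_\lambda$ commutes
with $\N(t)$ and $E_\a$ is $\N_\a$-bimodular.

For localized $y$, consider the iterated graded commutator
\[
(g_1,\dots,g_n)\longmapsto\omega([\psi(g_1),[\dots,[\psi(g_n),y]\dots]]).
\]
This is a bounded antisymmetric multilinear form, and it depends only on the
restrictions $g_i|_I$. If all $g_i$ have negative momenta, it equals
$\omega(\psi(g_1)\cdots\psi(g_n)y)$. Consequently the $n$-particle wave function of
$y\Omega$ is, up to a constant, the value of this form at $g_i=e^{ip_iu}1_I(u)$. It is
thus real analytic. Since $e_\a y\Omega=y\Omega$, Step 2 shows:
\begin{equation}\label{eq:full}
\mbox{if $y$ is localized and $y\Omega$ has a nonzero component in $\F^n$, then }
\F^n\subset\K.
\end{equation}

For large $\lambda$, $y_\lambda$ is close in norm to a nontrivial projection, so it is
not a scalar. Hence $\F^n\subset\K$ for some even $n\ge2$. By \eqref{eq:D}, all Wick
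monomials $w=\,:\!\psi(g_1)\cdots\psi(g_n)\!:$ with $g_i\in L^2(I)$ belong to $\D$, and
they are localized. The vectors $w\Omega$ are total in $\F^n$.

Choose real $g_i$ such that the $g_i^+$ are linearly independent. Let $(\zeta_i)$ be
the dual basis in their span, and let $\zeta_0\ne0$ be orthogonal to this span. The
two-particle component of $w(\zeta_2\wedge\dots\wedge\zeta_n\wedge\zeta_0)$ is a nonzero
multiple of $g_1^+\wedge\zeta_0$. So for some Wick monomial $w'$ of the same kind,
$ww'\Omega$ has a nonzero component in $\F^2$. By \eqref{eq:full}, $\F^2\subset\K$. Then
$\D$ contains all bilinears in $\N_\a$ by \eqref{eq:D}, and $\F_\a^\ev\subset\K$.
\end{proof}

\begin{corollary}
Let $\G$ be a Dynkin diagram of type ADE with at least one edge. The algebras
$\M_\G(s)\cap\M_\G(t)'$ form a local Poincar\'e covariant net with positive energy, a
unique vacuum which is cyclic for every double cone, the Bisognano-Wichmann property
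and Haag duality. Its wedge algebras are injective. It is asymptotically complete with
respect to waves, and its S-matrix is $S|_{\H^\ev}\ne\1$.
\end{corollary}
\begin{proof}
The algebra generated by the double cones in $W_{\rm R}$ is modular invariant, and has
$\Omega$ as a cyclic vector. By \eqref{eq:takesaki} it equals $\M_\G$. This gives the
Bisognano-Wichmann property and Haag duality, and identifies the scattering theory of
the net with that of the triple. Injectivity passes from $\N$ to its fixed point
algebra under a finite group.
\end{proof}
As in the notion of strict locality in \cite{Tanimoto12}, additivity is not asserted.

\section{A minimal length in the BLS deformation}\label{bls}
\subsection{Local observables create large momenta}
Let $\A_0\ne\CC\1$ be a M\"obius covariant net on $\H_0$ with translation generator
$P$, and write $x(t)=\Ad e^{itP}(x)$. In this section
\[
\H=\H_0\otimes\H_0,\qquad S=e^{i\k P\otimes P},\qquad \k>0,
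\]
and $\M_\k$ is the algebra \eqref{eq:MS}. It is unitarily equivalent to the BLS
deformation of the chiral net \cite[Section 4.2]{Tanimoto12}.

We write $x^{(1)}=x\otimes\1$, $x^{(2)}=\1\otimes x$ and
$\tilde x^{(j)}=\Ad S(x^{(j)})$. Thus $\tilde x^{(2)}$ acts as $x(\k p)$ on the fibre
$P^{(1)}=p$. Let $F_j$ be the spectral projection of $P^{(j)}$ for $[0,1]$.

Let $\A_r=\M_\k(r,-r)\cap\M_\k(-r,r)'$ be the algebra of the double cone $(-r,r)^2$. It
commutes with
\[
\B_r=\{x^{(j)},\ \tilde y^{(j)}:x\in\A_0((-\infty,-r)),\ y\in\A_0((r,\infty)),\ j=1,2\}''.
\]

\begin{lemma}\label{lm:isometry}
If $\A_r\ne\CC\1$, then for $j=1$ or $j=2$ the infimum of $\|F_jv\Omega\|$ over the
isometries $v\in\A_{10r}$ is zero.
\end{lemma}
\begin{proof}
Take a nonscalar $z\in\A_r$. Let $\C$ and $\R\subset\A_{10r}$ be the von Neumann
algebras generated by $\Ad T(t)(z)$ for $t\in[-r,r]^2$ and $t\in[-9r,9r]^2$,
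respectively.

We first recall Borchers' argument \cite{Borchers67} that each nonzero projection
$p\in\C$ is the range projection of an isometry in $\R$. We work on
$\overline{\R\Omega}$, where $\R$ acts faithfully. By the Reeh-Schlieder argument, this
space is translation invariant. It is already generated from $\Omega$ by the algebra
$\R_0$ of the translates of $z$ with $t$ near $(5r,-5r)$, and $\R_0$ commutes with $p$.
Let $p'\in\R'$ be the projection onto $(\R p\Omega)^\perp$. Then $p'p$ kills $\Omega$
and commutes with $\R_0$, so $p'p=0$.

By \cite[Theorem III.1]{Borchers67}, if two orthogonal projections commute under small
translations of one of them by a unitary group with positive generator, then they stay
orthogonal under all these translations. We apply this to time translations. Averaging
in time gives $\omega(p)p'\Omega=0$, so $p'=0$. Hence $p\Omega$ and $\Omega$ are both
cyclic for $\R$, which implies $p\sim\1$ in $\R$.

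Now suppose that the infimum is $\epsilon>0$ for a given $j$. Then
$\|pF_j\|\ge\epsilon$ for all nonzero projections $p\in\C$. Applying this to a spectral
projection of $|y|$, we get $\|y\|\le(2/\epsilon)\|yF_j\|$ for all $y\in\C$. The same
holds for all translates of $\C$.

Let $z_t=\Ad e^{itP^{(j)}}(z)$, and let $\chi$ be a normal functional on $B(\H)$. Let
$\mathcal I$ be the space of $g\in L^1(\RR)$ with $\hat g=0$ on $[-2,\infty)$. For
$g\in\mathcal I$ we have $\int g(t)z_t\,dt\,F_j=0$. Hence, for any $s$ and
$f\in L^1((s-r,s+r))$,
\[
\left|\int f(t)\chi(z_t)\,dt\right|\le C\,{\rm dist}_{L^1}(f,\mathcal I).
\]
By the Hahn-Banach theorem, $\chi(z_t)$ agrees on $(s-r,s+r)$ with a bounded function
whose spectrum lies in a half-line. Such a function cannot vanish on an interval unless
it is zero. So if $\chi(z_t)$ vanishes on an interval, it vanishes everywhere.

Since $z_t$ commutes with $\B_{2r}$ for $|t|<r$, it does so for all $t$. Thus $z$
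commutes with $\A_0(I)^{(j)}$ for all left half-lines $I$, hence with
$B(\H_0)^{(j)}$. This cannot happen for both values of $j$.
\end{proof}

\subsection{States which coincide with the vacuum outside a point}
Let $\B$ be the norm closure of $\bigcup_{r>0}\B_r$. In this subsection we suppose that
$\phi$ is a state on $B(\H)$, not necessarily normal, with
\begin{equation}\label{eq:state}
\phi|_\B=\omega|_\B,\qquad \phi(F_1)=0,
\end{equation}
and we derive a contradiction. We work in the GNS representation of $\phi$, with
cyclic vector $\Psi$, and omit the representation from the notation.

Call $x\in B(\H_0)$ {\bf smooth} if $t\mapsto x(t)$ is smooth in norm. Let $\sigma$ and
$J$ be the modular objects of $\A_0(\RR_+)$. For a smooth $x\in\A_0((1,2))$ and a
Gaussian $g$, put
\[
b'=\int g(s)\sigma_s(x)\,ds\in\A_0(\RR_+),\qquad
b=J\sigma_{-i/2}(b'^*)J\in\A_0(\RR_-).
\]
Then $b\Omega=b'\Omega$. Both operators are Gaussian averages of dilates of smooth
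elements of $\A_0((1,2))$ or $\A_0((-2,-1))$, and in particular they are smooth.
Since $\A_0((1,2))$ is not abelian, we can choose two such pairs with
$[b_1',b_2']\ne0$. Then
\[
\gamma:=\|[b_1,b_2]\Omega\|^2=\|[b_2',b_1']\Omega\|^2>0.
\]
A subscript $\delta$ denotes dilation by the factor $\delta$. Define, on the second
tensor factor,
\[
G_\delta=(b_{1,\delta}-b'_{1,\delta})^{(2)},\qquad
H_\delta=b_{2,\delta}^{(2)}-\tilde b_{2,\delta}'^{\,(2)},\qquad
C_\delta=[b_{1,\delta},b_{2,\delta}]^{(2)}.
\]
Both $G_\delta$ and $H_\delta$ annihilate $\Omega$. We have $H_\delta,C_\delta\in\B$, so
$H_\delta\Psi=0$.

\begin{lemma}\label{lm:orthogonal}
If a vector $\Xi$ satisfies $G_\delta\Xi\to0$ as $\delta\to0$, then $\Xi\perp\Psi$.
\end{lemma}
\begin{proof}
All three families commute with $F_1$, and $F_1\Psi=0$. So we may restrict to the range
of $\1-F_1$. There the operator $\tilde b_{2,\delta}'^{\,(2)}$ is localized to the right
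of the point $\k$. On the other hand, up to an error tending to $0$ in norm, $b_{i,\delta}$
and $b'_{i,\delta}$ are localized in an arbitrarily small neighbourhood of $0$.
Consequently $\|[G_\delta,H_\delta]-C_\delta\|\to0$. It follows that, with $c$
independent of $\delta$,
\[
C_\delta^*C_\delta\le c\,(G_\delta^*G_\delta+H_\delta^*H_\delta)+o(1).
\]
Moreover, the commutator of any two of these operators or their adjoints, taken at
scales $\delta$ and $\delta'$, tends to $0$ in norm as $\delta\to0$ and
$\delta'/\delta\to0$.

Fix $n$ and take scales $1\gg\delta_1\gg\dots\gg\delta_n$. Put
\[
A=\frac cn\sum_lG_{\delta_l}^*G_{\delta_l},\qquad
R=\gamma+\frac1n\sum_l\left(cH_{\delta_l}^*H_{\delta_l}-C_{\delta_l}^*C_{\delta_l}\right).
\]
If the scales are small and far enough apart, then
\[
A+R\ge\gamma/2,\qquad \|[A,R]\|=O(1/n),\qquad \|A\Xi\|\le1/n.
\]
Also $\|R\Psi\|=\|R\Omega\|=O(n^{-1/2})$, because dilations converge weakly to the
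projection onto the vacuum. With $Q=(A+R)^{-1}$ we obtain
\[
\<\Psi,\Xi\>=\<\Psi,QA\Xi\>+\<R\Psi,Q\Xi\>+\<\Psi,[Q,R]\Xi\>=O(n^{-1/2}).
\]
Since $n$ is arbitrary, the lemma follows.
\end{proof}

For smooth $x$ and $h\in C_c^\infty(\RR)$, put
\[
\check h(t)=\frac1{2\pi}\int e^{-ikt}h(k)\,dk,\qquad x_h=\int\check h(t)x(t)\,dt.
\]

\begin{lemma}\label{lm:shift}
If $\supp h\subset(0,\infty)$ and $x_1,x_2\in B(\H_0)$, then
$G_\delta\,x_1^{(1)}\tilde x_h^{(1)}x_2^{(1)}\Psi\to0$ as $\delta\to0$.
\end{lemma}
\begin{proof}
We have the norm convergent formula
\begin{equation}\label{eq:exchange}
G_\delta\,\tilde x_h^{(1)}=\int\Ad S(x(t)^{(1)})\,Y_\delta(t)\,dt,\qquad
Y_\delta(t)=\frac1{2\pi}\int e^{-ikt}h(k)\,G_\delta(-\k k)\,dk.
\end{equation}
Indeed, after conjugation by $S^*$ it reads
\[
f(P)x_h=\int x(t)f_t(P)\,dt,\qquad
f_t(p)=\frac1{2\pi}\int e^{-ikt}h(k)f(p+k)\,dk,
\]
for the function $f(p)=G_\delta(-\k p)$, whose values act on the other tensor factor.
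This identity is immediate for $f(p)=e^{isp}$. It extends to smooth functions with
bounded derivatives by Fourier expansion and a cutoff.

The operators $G_\delta$ and $Y_\delta(t)$ commute with $x_1^{(1)}$ and $x_2^{(1)}$. Two
integrations by parts in \eqref{eq:exchange} therefore bound the norm in question by a
constant times
\[
\max_{l\le2}\ \sup_{k\in\supp h}\|(\partial^lG_\delta)(-\k k)\Psi\|,
\]
where $\partial$ is the derivative with respect to translations.

Let $2r=\k\min\supp h$. Splitting the Gaussian integrals, we can write
$\partial^lG_\delta$ as an element of $\A_0((-r,r))^{(2)}$ plus a remainder. The remainder
tends to $0$ in norm: it only involves dilates of size at least $r/2$, whose
derivatives are uniformly bounded and whose total weight tends to $0$. So
$(\partial^lG_\delta)(-\k k)=y_0+y_1$, with $y_0\in\B_r$ and $\|y_1\|\to0$ uniformly in
$k\in\supp h$. This operator annihilates $\Omega$. Hence
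$\|y_0\Psi\|=\|y_0\Omega\|\le\|y_1\|$, and the claim follows.
\end{proof}

\begin{proposition}\label{pr:nostate}
No state satisfies \eqref{eq:state}.
\end{proposition}
\begin{proof}
By the two lemmas, $\phi(x_1^{(1)}\tilde x_h^{(1)}x_2^{(1)})=0$ when
$\supp h\subset(0,\infty)$. Taking adjoints, the same holds when
$\supp h\subset(-\infty,0)$. Hence the bounded continuous function
\[
t\longmapsto\phi\left(x_1^{(1)}\Ad S(x(t)^{(1)})\right)
\]
has spectrum in $\{0\}$, so it is constant.

Take $x_1\in\A_0((-2,-1))$ and a smooth $x\in\A_0((1,2))$. For $t\ge0$ the function
equals $\omega(x_1x(t))$, which tends to $\omega(x_1)\omega(x)$ as $t\to\infty$. Thus
$\omega(x_1x)=\omega(x_1)\omega(x)$. By the Reeh-Schlieder property $x$ is a scalar,
which contradicts $\A_0\ne\CC\1$.
\end{proof}

\subsection{Triviality of small double cones}
\begin{theorem}\label{th:minimal}
For every M\"obius covariant net $\A_0\ne\CC\1$ there is $c>0$ such that, for all
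$\k>0$,
\[
\M_\k\cap\M_\k(t_+,t_-)'=\CC\1\qquad
\mbox{whenever } t_+<0<t_- \mbox{ and } |t_+t_-|<c\k.
\]
In particular, the BLS deformation of a nontrivial chiral net is not strictly local.
\end{theorem}
\begin{proof}
Dilating the two tensor factors independently shows that triviality depends only on
$|t_+t_-|/\k$. So it suffices to find one $r$ with $\A_r=\CC\1$, for a fixed $\k$.

If there is none, Lemma \ref{lm:isometry} gives an index $j$, numbers $r_n\to0$ and
isometries $v_n\in\A_{r_n}$ with $F_jv_n\Omega\to0$. The state
$\omega(v_n^*\cdot v_n)$ coincides with $\omega$ on $\B_{r_n}$. A weak$^*$ limit point of
these states satisfies \eqref{eq:state}, after exchanging the tensor factors if $j=2$.
This contradicts Proposition \ref{pr:nostate}.
\end{proof}

\section{Conclusion and outlook}\label{conclusion}
Both answers to the question of strict locality occur among the massless wedge-local
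nets of \cite{Tanimoto12}. A fermionic scattering function with a single zero gives an
interacting local net, while the S-matrix $e^{i\k P\otimes P}$ forces a minimal length
for every chiral component. The latter case includes the $U(1)$-current model with
$\f(s)=e^{i\k s}$.

We have not obtained a classification of all inner functions. For a Blaschke product
of degree $d$, the constant $\frac12$ in the proof of Lemma \ref{lm:density} becomes
$d/2$, and the estimate no longer closes when $d\ge2$. Graphs of affine type are
marginal in the same way. For the $U(1)$-current net the bound $C_\q\le\1$ is missing,
and we do not decide strict locality for nonconstant $\f$ other than $e^{i\k s}$.
Theorem \ref{th:minimal} also leaves open whether large double cones contain
observables in the BLS deformation.

Finally, our identification of the one-edge model with the flow of
\cite{Zamolodchikov91} concerns only the S-matrix. It would be interesting to prove
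that its short-distance limit is the tricritical Ising net.

\end{document}
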